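# The abstract automorphism group determines complex Euclidean space

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $n\ge2$. We prove that a connected complex manifold whose holomorphic automorphism group is isomorphic to $\operatorname{Aut}(\mathbb C^n)$ as an abstract group is biholomorphic to $\mathbb C^n$, provided that it is Stein or has dimension at most $n$. This answers a question of Buzzard and Merenkov. We classify all such manifolds of dimension less than $2n$, and show that $Z\times\mathbb C^2$ is determined among Stein manifolds, up to complex conjugation, for every Stein manifold $Z$. For all Stein manifolds with the density property, we show that abstract isomorphisms between point stabilizers are induced by biholomorphic or antibiholomorphic maps.

## 1. Introduction

All manifolds are connected and second countable. We write $\operatorname{Aut}(M)$ for the group of holomorphic automorphisms of $M$, and $\overline M$ for the conjugate complex manifold.

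### Previous results

Buzzard and Merenkov [BM] proved that $\mathbb C^n$ is determined by its semigroup of holomorphic endomorphisms. Andrist [An] extended this to Stein spaces containing a properly embedded complex line; see [AZ] for recent progress. In a semigroup the points are visible as the constant maps, but a group offers no such starting point. Buzzard and Merenkov asked whether a purely algebraic isomorphism $\operatorname{Aut}(M)\cong\operatorname{Aut}(\mathbb C^n)$ forces $M\cong\mathbb C^n$.

To my knowledge, the best previous results are the following.

* Ahern and Rudin [AR] showed that the abstract groups $\operatorname{Aut}(\mathbb C^n)$ are pairwise non-isomorphic.
* Isaev [Is] and Isaev–Kruzhilin [IK] proved that $M\cong\mathbb C^n$ if $\dim M=n$ and the isomorphism is a homeomorphism. Under the same two assumptions, $\mathbb C^k\times(\mathbb C^*)^l$ and $\mathbb B^k\times\mathbb C^l$ were characterized among Stein manifolds in [KS] and [BKS].
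* Cantat, Regeta and Xie [CRX] proved that affine space is determined among connected affine varieties by its abstract group of polynomial automorphisms. Their proof uses the degree filtration, which is not available for holomorphic maps.

### New results

**Theorem A.** *Let $n\ge2$, and let $M$ be a complex manifold which is Stein or has dimension less than $2n$. Then $\operatorname{Aut}(M)$ and $\operatorname{Aut}(\mathbb C^n)$ are isomorphic as abstract groups if and only if*
$$M\cong\mathbb C^n\times F,\qquad \mathcal O(F)=\mathbb C,\qquad \operatorname{Aut}(F)=\{1\}.$$

*In particular, if the groups are isomorphic and $M$ is Stein or $\dim M\le n$, then $M\cong\mathbb C^n$. In that case, on the subgroup generated by affine maps and overshears, each isomorphism is conjugation by a biholomorphic or antibiholomorphic map.*

The last subgroup is dense by the Andersén–Lempert theorem [AL]. The factor $F$ can be a compact curve without automorphisms, as noted in the algebraic setting in [CRX]. Some hypothesis on $M$ is needed: in Section 6 we construct a domain in $\mathbb C^{7n}$ whose automorphism group is isomorphic to $\operatorname{Aut}(\mathbb C^n)$.

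**Theorem B.** *Let $Z$ and $M$ be Stein manifolds of arbitrary dimensions. If $\operatorname{Aut}(M)$ and $\operatorname{Aut}(Z\times\mathbb C^2)$ are isomorphic as abstract groups, then $M$ is biholomorphic to $Z\times\mathbb C^2$ or to $\overline Z\times\mathbb C^2$.*

A manifold has the *density property* if its $\mathbb C$-complete holomorphic vector fields generate a dense Lie subalgebra of all holomorphic vector fields. Examples include $\mathbb C^n$ for $n\ge2$ and the complex semisimple Lie groups; see [FK]. Write $\operatorname{Aut}(X,x)$ for the stabilizer of $x\in X$.

**Theorem C.** *Let $X$ and $Y$ be Stein manifolds with the density property, of dimension at least two.*

1. *Every abstract isomorphism $\operatorname{Aut}(X,x)\to\operatorname{Aut}(Y,y)$ is conjugation by a biholomorphic or antibiholomorphic map $X\to Y$ taking $x$ to $y$.*
2. *Every continuous isomorphism $\operatorname{Aut}(X)\to\operatorname{Aut}(Y)$ is conjugation by a biholomorphic or antibiholomorphic map $X\to Y$.*

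Buzzard and Merenkov also proposed extending their main theorem to manifolds with the density property. The next theorem does this, with a hypothesis on automorphisms only.

**Theorem D.** *Let $X$ be as in Theorem C, and let $\psi$ be a bijection from $X$ onto a complex manifold $M$. If $\psi g\psi^{-1}$ is holomorphic for every $g\in\operatorname{Aut}(X)$, then $\psi$ is biholomorphic or antibiholomorphic.*

I do not know whether continuity can be dropped in Theorem C(2), even for $X=Y=\mathbb C^n$. Theorems A and B do not depend on this.

The proof of Theorems A and B has three steps. First, the isomorphism is automatically continuous on shears. Second, the resulting vector fields satisfy a linear recurrence at each point of $M$, and the mean of its characteristic roots is a global coordinate. Third, a dimension count or pluripotential theory shows that translations act holomorphically or antiholomorphically in the parameter.

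## 2. Conventions

We identify a holomorphic vector field with the corresponding real field. Holomorphic vector fields form a Fréchet space $\operatorname{Vect}(M)$. We use two standard facts.

**(S1)** The group $\operatorname{Aut}(M)$ is Polish in the compact-open topology. A homomorphism of Polish groups with closed graph is continuous. A continuous bijective homomorphism of Polish groups is a homeomorphism.

**(S2)** A continuous homomorphism $\mathbb R\to\operatorname{Aut}(M)$ is the flow of an $\mathbb R$-complete holomorphic vector field [BoM].

## 3. Automatic continuity on shears

Let $B$ be a Stein manifold of positive dimension. For $f\in\mathcal O(B)$ and $u\in\mathcal O^*(B)$, define automorphisms of $B\times\mathbb C$ by
$$a_f(b,w)=(b,w+f(b)),\qquad d_u(b,w)=(b,u(b)w).$$
They form abelian groups $A$ and $D$.

Each of these groups is its own centralizer. Indeed, an automorphism commuting with all $a_c$, $c\in\mathbb C$, has the form $(\varphi(b),w+h(b))$. One commuting with all $d_c$, $c\in\mathbb C^*$, has the form $(\varphi(b),h(b)w)$. Commutation with all of $A$, or with all of $D$, then forces $\varphi=\mathrm{id}$.

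Fix a complex manifold $M$ of dimension $m$ and an abstract isomorphism
$$\Phi:\operatorname{Aut}(B\times\mathbb C)\to\operatorname{Aut}(M).$$
The next lemma uses the gliding hump method of automatic continuity theory [Si].

**Lemma 1.** *The maps $f\mapsto\Phi(a_f)$ and $u\mapsto\Phi(d_u)$ are homeomorphisms onto closed subgroups.*

*Proof.* The groups $\Phi(A)$ and $\Phi(D)$ are centralizers, hence closed. Let $\tau$ be the Polish group topology on $\mathcal O(B)$ transported from $\Phi(A)$. Since $d_ua_fd_u^{-1}=a_{uf}$, multiplication by $u-1$ is $\tau$-continuous for every unit $u$.

Let $\Delta$ be the set of $b\in B$ such that evaluation at $b$ is not $\tau$-continuous. Being additive, such an evaluation is unbounded on every $\tau$-neighbourhood of $0$.

Suppose that a compact set contains distinct points $b_1,b_2,\ldots$ of $\Delta$. Embed $B$ in a Euclidean space and let $g_j$ be a generic affine function vanishing at $b_j$. Then $m_j=e^{g_j}-1$ vanishes at $b_j$ and at no other $b_k$. Choose $f_k\in\mathcal O(B)$ inductively so that
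$$\Big|\sum_{j\le k}(m_1\cdots m_{j-1}f_j)(b_k)\Big|>k.$$
Each $f_k$ can be taken arbitrarily $\tau$-close to $0$. Imposing finitely many smallness conditions at each step, we arrange that all the series
$$r_j=f_j+m_jf_{j+1}+m_jm_{j+1}f_{j+2}+\cdots$$
converge in $\tau$. Then $r_j=f_j+m_jr_{j+1}$, so
$$r_1=\sum_{j\le k}m_1\cdots m_{j-1}f_j+m_1\cdots m_k\,r_{k+1}.$$
Hence $|r_1(b_k)|>k$ for all $k$, which is impossible.

Thus $\Delta$ is discrete, and the $\tau$-continuous evaluations separate the elements of $\mathcal O(B)$. The identity map from $\tau$ to the usual topology therefore has closed graph. By (S1) it is a homeomorphism.

Finally, $d_ua_1d_u^{-1}=a_u$ shows that $\Phi(d_u)\mapsto u$ is continuous, and (S1) applies again. ∎

Let $\xi_f$ and $\eta_g$ be the vector fields generating the real flows $\Phi(a_{tf})$ and $\Phi(d_{\exp(tg)})$. The maps $\xi,\eta:\mathcal O(B)\to\operatorname{Vect}(M)$ are $\mathbb R$-linear, and $\xi$ is injective. Convergence of vector fields implies local convergence of their flows, so $\xi$ has closed graph and is continuous. The group relations give
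$$\Phi(a_h)_*\xi_f=\xi_f,\qquad \Phi(d_u)_*\xi_f=\xi_{uf},\qquad \Phi(\varphi\times\mathrm{id})_*\xi_f=\xi_{f\circ\varphi^{-1}}\tag{1}$$
for $\varphi\in\operatorname{Aut}(B)$.

**Lemma 2.** *For every $p\in M$, the ideal*
$$I_p=\{f:\ \xi_{gf}(p)=0\text{ for all }g\in\mathcal O(B)\}$$
*has real codimension at most $2m(2m+1)$.*

*Proof.* The real subspaces $\mathfrak a=\{f:\xi_f(p)=0\}$ and $\mathfrak d=\{g:\eta_g(p)=0\}$ have codimension at most $2m$.

If $g\in\mathfrak d$, then $\Phi(d_{\exp(tg)})$ fixes $p$, so $e^{tg}\mathfrak a\subset\mathfrak a$ by (1). Differentiating in $t$ gives $g\mathfrak a\subset\mathfrak a$.

Let $g_1,\dots,g_k$, with $k\le2m$, span a real complement of $\mathfrak d$. Then $I_p$ contains every $f\in\mathfrak a$ such that $g_1f,\dots,g_kf\in\mathfrak a$. ∎

## 4. Recovering a coordinate

In Sections 4–6 we take $B=Z\times\mathbb C$, with coordinate $z$ on the last factor. Let $t_c\in\operatorname{Aut}(B\times\mathbb C)$ be the translation $z\mapsto z+c$.

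Split $\xi=\alpha+\beta$ into its complex linear and antilinear parts:
$$\alpha(f)=\tfrac12(\xi_f-i\xi_{if}),\qquad \beta(f)=\tfrac12(\xi_f+i\xi_{if}).$$
Both satisfy (1). Replacing $M$ by $\overline M$ interchanges them.

**Lemma 3.** *Suppose that $\alpha$ is not zero on $\mathbb C[z]$. Then there is $\mu\in\mathcal O(M)$ with*
$$\mu\circ\Phi(t_c)=\mu+c\qquad(c\in\mathbb C).$$
*Moreover, $\mu\circ\Phi(h)=\mu$ whenever $h$ commutes with all $a_f$, $f\in\mathbb C[z]$.*

*Proof.* For $p\in M$, consider the ideal
$$J_p=\{P\in\mathbb C[z]:\ \alpha(QP)(p)=0\text{ for all }Q\in\mathbb C[z]\}.$$
It contains $I_p\cap\mathbb C[z]$. By Lemma 2 it has a monic generator $P_p$ whose degree is bounded independently of $p$. Let $d$ be the largest of these degrees. By hypothesis, $d\ge1$.

Put $v_j(p)=(\alpha(z^{j+k})(p))_{k\ge0}$, a sequence of tangent vectors at $p$. Then $\sum c_jz^j\in J_p$ if and only if $\sum c_jv_j(p)=0$. Thus $\deg P_p=d$ exactly when $v_0(p),\dots,v_{d-1}(p)$ are linearly independent. This defines the complement $M_0$ of a proper analytic subset. By Cramer's rule, the coefficients of $P_p$ are holomorphic on $M_0$.

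We claim that the roots of $P_p$ are locally bounded on all of $M$. Fix a Hermitian metric and a compact set $L\subset M$. Continuity of $\alpha$ gives $C,r>0$ with
$$|\alpha(f)(p)|\le C\sup_{|z|\le r}|f|\qquad(p\in L,\ f\in\mathbb C[z]).$$
Suppose that $p\in L$ and $P_p=(z-\lambda)R$. Since $R\notin J_p$, there is $Q$ with $\alpha(QR)(p)\ne0$. On the other hand,
$$\alpha(z^kQR)(p)=\lambda^k\alpha(QR)(p)\qquad(k\ge0).$$
Hence $|\lambda|\le r$, proving the claim.

For $p\in M_0$, let $\mu(p)$ be the mean of the roots of $P_p$, counted with multiplicity. By Riemann's extension theorem, $\mu$ extends holomorphically to $M$. By (1), $P_{\Phi(t_c)p}(z)=P_p(z-c)$, which gives the first identity. If $h$ is as in the statement, then $\Phi(h)$ preserves all $\alpha(f)$ with $f\in\mathbb C[z]$, so $P_{\Phi(h)p}=P_p$. ∎

## 5. Complex time on Stein manifolds

The use of plurisubharmonic functions to pass from real to complex time goes back to Forstnerič [Fo]. The following lemma needs no Liouville-type assumption on $M$.

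**Lemma 4.** *Let $\theta_0,\dots,\theta_m$ be commuting $\mathbb R$-complete holomorphic vector fields on an $m$-dimensional Stein manifold $M$. Then $i\sum y_j\theta_j$ is $\mathbb R$-complete for some $y\in\mathbb R^{m+1}\setminus\{0\}$.*

*Proof.* Write $\theta_c=\sum c_j\theta_j$, and embed $M$ as a closed submanifold of $\mathbb C^N$.

Consider a holomorphic family of pairs $(p,c)\in M\times\mathbb C^{m+1}$ over a connected parameter manifold. Let $\sum_l\gamma_l\zeta^l$ be the Taylor series of the complex integral curve of $\theta_c$ through $p$. This curve is entire exactly when $l^{-1}\log|\gamma_l|\to-\infty$, and then it remains in $M$.

The functions $l^{-1}\log|\gamma_l|$ are plurisubharmonic or identically $-\infty$, and they are locally uniformly bounded above. By Bedford–Taylor [BT], their upper limit is either identically $-\infty$ or agrees off a locally pluripolar set with a plurisubharmonic function. We obtain:

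> $(*)$ If the curve is entire for a set of parameters that is not locally pluripolar, then it is entire for all parameters.

Near a point where the $\theta_j$ have maximal rank, choose a ball $U$ and a holomorphic map $\nu:U\to\mathbb C^{m+1}\setminus\{0\}$ with $\theta_{\nu(p)}(p)=0$.

Fix $p\in U$ and put $c=\nu(p)$. Using the real flows, define
$$\gamma(\zeta)=\exp\big(\theta_{\zeta\bar c+\bar\zeta c}\big)(p),\qquad\zeta\in\mathbb C.$$
The field $\theta_c$ vanishes at $p$ and is invariant under these flows, so it vanishes along $\gamma$. In holomorphic coordinates,
$$\partial_{\bar\zeta}\gamma=\theta_c(\gamma)=0,\qquad\partial_\zeta\gamma=\theta_{\bar c}(\gamma).$$
Thus the integral curve of $\theta_{\overline{\nu(p)}}$ through $p$ is entire.

The family $(p,q)\mapsto(p,\overline{\nu(q)})$ is holomorphic on the product of $U$ with its conjugate manifold. The diagonal is a real-analytic totally real submanifold of maximal dimension, so it is not locally pluripolar. By $(*)$, the integral curve of $\theta_{\overline{\nu(q)}}$ through $p$ is entire for all $p,q\in U$. Fix $q$ and apply $(*)$ again, now with $p$ ranging over $M$. It follows that $\theta_{\overline{\nu(q)}}$ is $\mathbb C$-complete.

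Choose a complex multiple $x+iy$ of $\overline{\nu(q)}$ with $x,y$ real and $y\neq0$. Then $i\theta_y=\theta_{x+iy}-\theta_x$ is a difference of commuting $\mathbb R$-complete fields, so it is $\mathbb R$-complete. ∎

**Proposition 5.** *If $M$ is Stein, then $\alpha=0$ or $\beta=0$.*

*Proof.* Apply Lemma 4 to $\theta_j=\xi_{z^j}$. We obtain a nonzero polynomial $f_0(z)$ such that $i\xi_{f_0}$ is $\mathbb R$-complete. Its flow commutes with $\Phi(A)$, hence lies in $\Phi(A)$. By Lemma 1, $i\xi_{f_0}=\xi_{f_1}$ for some $f_1\in\mathcal O(B)$.

Push this identity forward by $\Phi(d_{\exp(tg)})$ and differentiate in $t$. This gives
$$i\xi_{gf_0}=\xi_{gf_1}\qquad(g\in\mathcal O(B)).$$
In particular $\xi_{f_1^2}=i\xi_{f_0f_1}=-\xi_{f_0^2}$, so $f_1=\pm if_0$.

After replacing $M$ by $\overline M$ if necessary, $\beta$ therefore vanishes on $f_0\mathcal O(B)$. By (1), it also vanishes on $f_0(z-c)\mathcal O(B)$. For suitable $c$ the two polynomials are coprime, so $\beta=0$. ∎

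## 6. Proofs of Theorems A and B

**Lemma 6.** *Let $S$ be a Stein manifold, and let $K$ be $\mathcal O(S)$ or $\mathcal O^*(S)$. Then $K$ is the largest abelian normal subgroup of $K\rtimes\operatorname{Aut}(S)$.*

*Proof.* Suppose that $g$ lies in an abelian normal subgroup and projects to $\varphi\in\operatorname{Aut}(S)$. Then $[g,[g,k]]=1$ for all $k\in K$. In additive notation, this says
$$k-2k\circ\varphi+k\circ\varphi^2=0.$$
If $\varphi(b)\ne b$, choose $f\in\mathcal O(S)$ equal to $1$ at $\varphi(b)$ and to $0$ at $b$ and $\varphi^2(b)$. Then $k=f$, or $k=e^f$, violates the identity. ∎

### Proof of Theorem B

By Proposition 5 we may assume that $\xi$ is complex linear, after replacing $M$ by $\overline M$ if necessary. Then $c\mapsto\Phi(a_c)$ is a holomorphic action of $\mathbb C$.

Let $s$ interchange the coordinates $z$ and $w$, and put $v=\mu\circ\Phi(s)$, with $\mu$ from Lemma 3. Then $v\circ\Phi(a_c)=v+c$. Consequently
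$$M\cong B'\times\mathbb C,\qquad B'=v^{-1}(0),$$
where $B'$ is Stein and $\Phi(a_c)$ is translation by $c$ in the last factor. We use primes for the shear groups of this product.

The centralizer of $\{a_c:c\in\mathbb C\}$ is $\mathcal O(B)\rtimes\operatorname{Aut}(B)$, and similarly for $B'$. Lemma 6 gives $\Phi(A)=A'$. Thus $\Phi(a_f)=a'_{\lambda(f)}$ for a complex linear homeomorphism $\lambda:\mathcal O(B)\to\mathcal O(B')$ with $\lambda(1)=1$.

The normalizer of $A$ permutes the $A$-orbits $\{b\}\times\mathbb C$. It therefore consists of the maps $(\varphi(b),u(b)w+h(b))$, and its quotient by $A$ is $\mathcal O^*(B)\rtimes\operatorname{Aut}(B)$. A second application of Lemma 6 gives $\Phi(d_u)\in d'_{u'}A'$ for some unit $u'$.

Hence $\lambda(uf)=u'\lambda(f)$, and taking $f=1$ gives $u'=\lambda(u)$. Put $u=e^{tg}$ and differentiate to obtain
$$\lambda(gf)=\lambda(g)\lambda(f).$$
So $\lambda$ is an isomorphism of Fréchet algebras. The continuous characters of the algebra of a Stein manifold are the point evaluations, so $\lambda$ is induced by a biholomorphism $B'\to B$. Thus $M\cong Z\times\mathbb C^2$. ∎

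### Proof of Theorem A

Suppose first that $\mathcal O(F)=\mathbb C$ and $\operatorname{Aut}(F)=\{1\}$. Every automorphism of $\mathbb C^n\times F$ descends to $\mathbb C^n$, and the induced maps between fibres are automorphisms of $F$. Hence $\operatorname{Aut}(\mathbb C^n\times F)\cong\operatorname{Aut}(\mathbb C^n)$.

Conversely, let $\Phi$ be given and take $Z=\mathbb C^{n-2}$. Write $T_c$ for translation by $c\in\mathbb C^n$. Translations in the coordinates other than $z$ commute with all $a_f$, $f\in\mathbb C[z]$. Thus, if $\alpha\ne0$ on $\mathbb C[z]$, Lemma 3 and permutations of coordinates give a holomorphic map $U:M\to\mathbb C^n$ with
$$U\circ\Phi(T_c)=U+c.$$
If $\beta\ne0$ on $\mathbb C[z]$, apply the same argument to $\overline M$ and conjugate the result. This gives a holomorphic map $V:M\to\mathbb C^n$ with
$$V\circ\Phi(T_c)=V+\bar c.$$

If both maps exist, the image of the differential of $(U,V)$ is a complex subspace containing all vectors $(c,\bar c)$. It is then $\mathbb C^{2n}$, so $\dim M\ge2n$.

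By this observation or by Proposition 5, we may assume that $\beta=0$ on $\mathbb C[z]$, replacing $M$ by $\overline M$ if necessary. Then $U$ exists and the action $c\mapsto\Phi(a_c)$ is holomorphic. Permuting coordinates shows that $c\mapsto\Phi(T_c)$ is a holomorphic action of $\mathbb C^n$. Therefore
$$M\cong\mathbb C^n\times F,\qquad F=U^{-1}(0),\qquad\Phi(T_c)=T_c\times\mathrm{id}.$$

The translation group is its own centralizer in $\operatorname{Aut}(\mathbb C^n)$. So every map $(x,p)\mapsto(x+h(p),\varphi(p))$, with $h\in\mathcal O(F)^n$ and $\varphi\in\operatorname{Aut}(F)$, is a translation. This means that $\mathcal O(F)=\mathbb C$ and $\operatorname{Aut}(F)=\{1\}$. These conclusions are unaffected by conjugating $M$. If $M$ is Stein or $\dim M\le n$, then $F$ is a point.

For the last assertion, we may now regard $\Phi$ as an automorphism of $\operatorname{Aut}(\mathbb C^n)$ fixing every translation. For affine $g$, the element $\Phi(g)g^{-1}$ centralizes the translations, so it is a translation. After conjugating by a translation, we have $\Phi(-\mathrm{id})=-\mathrm{id}$. Since linear maps commute with $-\mathrm{id}$, it follows that $\Phi$ fixes all affine maps.

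By the proof of Theorem B, $\Phi(a_f)=a_{f\circ\varphi}$ for some $\varphi\in\operatorname{Aut}(\mathbb C^{n-1})$. This $\varphi$ commutes with all affine maps, so it is the identity. Finally, $\Phi(d_u)$ lies in $d_uA$ and commutes with $d_2$, so it equals $d_u$. ∎

### An example

Let $\Gamma$ be the tree with seven vertices obtained by joining paths of lengths $1,2,3$ at a common endpoint. Give $(\mathbb C^n)^7$ coordinates $x_v\in\mathbb C^n$ indexed by the vertices. For each edge $e=vw$, put $\Sigma_e=\{x_v=\overline{x_w}\}$, and let
$$\Omega=(\mathbb C^n)^7\setminus\bigcup_e\Sigma_e.$$
*Then $\operatorname{Aut}(\Omega)\cong\operatorname{Aut}(\mathbb C^n)$.*

To see this, note that each $\Sigma_e$ has real codimension $2n\ge4$, so their union is removable for holomorphic functions. Every $h\in\operatorname{Aut}(\Omega)$ thus extends to an automorphism of $(\mathbb C^n)^7$ permuting these subspaces, say $h(\Sigma_e)=\Sigma_{e'}$.

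The maximal complex subspace of $\Sigma_e$ is $K_e=\{x_v=x_w=0\}$. Hence $dh(K_e)=K_{e'}$ along $\Sigma_e$. This holds everywhere, because $\Sigma_e$ is a set of uniqueness for holomorphic functions.

Two edges $e,f$ meet exactly when $K_e+K_f$ is a proper subspace. So $e\mapsto e'$ preserves adjacency of edges, and for our tree this forces $e'=e$.

It follows that $h_v$ depends only on $(x_v,x_w)$ for each edge $vw$. If $v$ is not a leaf, then $h_v$ depends only on $x_v$. For a neighbour $w$ of such a vertex, $h_w=\overline{h_v(\overline{x_w})}$ on $\Sigma_{vw}$, hence everywhere. Thus $h$ acts by one $g\in\operatorname{Aut}(\mathbb C^n)$ on one colour class of $\Gamma$, and by $x\mapsto\overline{g(\bar x)}$ on the other. Conversely, all these maps preserve $\Omega$.

## 7. Point stabilizers have a unique Polish topology

From now on $X$ is a Stein manifold with the density property and $\dim X\ge2$. We use two facts.

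**(D1)** Finite sums of $\mathbb C$-complete fields are dense in $\operatorname{Vect}(X)$. Indeed, their closure is invariant under automorphisms, hence under brackets with complete fields.

**(D2)** (Varolin [Va, Theorem 0.2].) Let $K\subset X$ be compact, and let $p,q$ lie outside its holomorphic hull $\widehat K$. Every invertible $l$-jet from $p$ to $q$ is the jet of an automorphism that is arbitrarily close to the identity on $K$ and has the $l$-jet of the identity on a prescribed finite subset of $K$.

In particular, $G=\operatorname{Aut}(X,x)$ is $k$-transitive on $X\setminus\{x\}$ for every $k$.

Call a word $W\in G*\langle t\rangle$ *nonconstant* if $W\notin G$. The next lemma is the usual argument that high transitivity excludes mixed identities; compare [HO].

**Lemma 7.** *If $W$ is nonconstant, then $W(g)\ne1$ for some $g\in G$.*

*Proof.* Write $W=g_rt^{e_r}\cdots g_1t^{e_1}g_0$, where $r\ge1$, $e_i=\pm1$, and $g_i\ne1$ whenever $e_i=-e_{i+1}$. Choose $q_0,\dots,q_r\in X\setminus\{x\}$ such that the sets $\{q_i,g_iq_i\}$ are pairwise disjoint, and $g_iq_i\ne q_i$ whenever $g_i\ne1$.

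The conditions $t^{e_i}(g_{i-1}q_{i-1})=q_i$ define a finite partial injection. Some $g\in G$ extends it, and then $W(g)q_0=g_rq_r\ne q_0$. ∎

If $\sigma\in G$ has infinite order, then the substitution $t\mapsto t\sigma t^{-1}$ takes nonconstant words to nonconstant words, by the normal form in a free product. So does $t\mapsto g[t,\sigma]=gt\sigma t^{-1}\sigma^{-1}$, for $g\in G$. Note that a nontrivial automorphism tangent to the identity at $x$ has infinite order.

The next proof uses an infinite system of nested equations, in the spirit of Dudley [Du].

**Proposition 8.** *The compact-open topology is the only Polish group topology on $G$.*

*Proof.* Let $\tau$ be a Polish group topology. Let $S$ be the normal subgroup consisting of compact-open limits in $G$ of sequences that tend to $1$ in $\tau$. By (S1), it suffices to show that $S=\{1\}$.

Suppose not. By (D2), a nontrivial element of $S$ fails to commute with some element tangent to the identity at $x$. Their commutator is an element $s\in S\setminus\{1\}$ tangent to the identity. Fix coordinates centred at $x$.

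*Claim.* For every nonconstant word $W$ there is $l\ge1$ such that the $l$-jet of $W(g)$ is unbounded as $g$ ranges over any $\tau$-neighbourhood of $1$.

Apply Lemma 7 to $W(tst^{-1})W(1)^{-1}$. We obtain a conjugate $s_1\in S$ of $s$ with $W(s_1)\ne W(1)$. Choose $l$ so that their $l$-jets differ. The $l$-jet of $s_1$ is unipotent, so the $l$-jet of $W(s_1^r)$ is polynomial in $r\in\mathbb Z$. It is nonconstant, hence unbounded. Each $s_1^r$ is a compact-open limit of elements tending to $1$ in $\tau$. This proves the claim.

Starting from $W_1=t$, we construct nonconstant words $W_k$. Given $W_k$, take $l_k$ from the claim. Choose $g_k$, as $\tau$-close to $1$ as required below, so that $W_k(g_k)$ has a Taylor coefficient of degree at most $l_k$ and modulus greater than $k^{l_k}$. By (D2), choose $\sigma_k\ne1$ with the $l_k$-jet of the identity at $x$. Put
$$W_{k+1}(t)=W_k(g_k[t,\sigma_k]).$$

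To specify the smallness of the $g_j$, define
$$h^{(j)}_{j+1}=1,\qquad h^{(j)}_k=g_k[h^{(j)}_{k+1},\sigma_k]\quad(k\le j).$$
For $k\le j$, the element $h_k^{(j)}$ does not involve $\sigma_j$. It depends $\tau$-continuously on $g_j$, and equals $h_k^{(j-1)}$ when $g_j=1$. We require these two elements to be within $2^{-j}$ of each other, for all $k\le j$, in a complete metric for $\tau$.

The $\tau$-limits $h_k=\lim_jh_k^{(j)}$ then exist and satisfy $h_k=g_k[h_{k+1},\sigma_k]$. Hence
$$h_1=W_k(g_k[h_{k+1},\sigma_k])\qquad\text{for all }k.$$
Since $h_{k+1}$ fixes $x$, the commutator has trivial $l_k$-jet. So $h_1$ and $W_k(g_k)$ have the same $l_k$-jet.

By Cauchy's estimates, there is $C\ge1$ such that the coefficients of $h_1$ of degree $d$ are bounded by $C^d$. For $k>C$ this is a contradiction. ∎

## 8. Proofs of Theorems C and D

Let $E$ be empty or equal to $\{x\}$. Let $G_X$ be the group of automorphisms fixing $E$, and let $\mathfrak g_X$ be the space of holomorphic fields vanishing on $E$.

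**Lemma 9.** *Let $\psi$ be a locally Lipschitz homeomorphism from $X\setminus E$ onto a complex manifold. If $\psi g\psi^{-1}$ is holomorphic for all $g\in G_X$, then $\psi$ is biholomorphic or antibiholomorphic.*

*Proof.* By Rademacher's theorem, $\psi$ has a nonzero differential at some point $p$. By (D2), the stabilizer of $p$ in $G_X$ induces the full complex linear group of $T_pX$. The kernel of $d\psi_p$ is invariant under this group, so it is zero. The dimensions agree, so $d\psi_p$ is invertible.

The pulled-back complex structure on $T_pX$ commutes with the complex linear group, so it is $\pm i$. By transitivity, $\psi$ is differentiable everywhere, with the same sign at every point. ∎

The next computation is of the kind used by Amemiya [Am] and Grabowski [Gr].

**Lemma 10.** *Let $\mathfrak h\subset\operatorname{Vect}(X)$ be a real Lie subalgebra of finite codimension. Then the ideal $I(\mathfrak h)=\{f\in\mathcal O(X):f\operatorname{Vect}(X)\subset\mathfrak h\}$ has finitely many common zeros.*

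*Proof.* Let $\mathfrak h_1$ be the kernel of the action of $\mathfrak h$ on $\operatorname{Vect}(X)/\mathfrak h$. It has finite real codimension $c$ in $\operatorname{Vect}(X)$. If $V,fV\in\mathfrak h_1$, then for every field $W$,
$$\Theta(W):=[V,fW]-[fV,W]=(Vf)W+(Wf)V\in\mathfrak h.$$
Therefore
$$(Vf)^2W=\Theta((Vf)W)-\tfrac12\Theta((Wf)V)\in\mathfrak h,$$
and $(Vf)^2\in I(\mathfrak h)$.

Given distinct common zeros $p_1,\dots,p_k$, choose $f$ with $df\ne0$ at each of them. The map $V\mapsto(Vf(p_j))_j$ is onto $\mathbb C^k$ and vanishes on a subspace of real codimension at most $2c$. So $k\le c$. ∎

### Proof of Theorem C

Define $E'\subset Y$, $G_Y$ and $\mathfrak g_Y$ in the same way. By Proposition 8 and (S1), in both parts of the theorem we have an isomorphism of topological groups $\Phi:G_X\to G_Y$.

Embed $X$ and $Y$ as closed submanifolds of Euclidean spaces, and write $|g|_K=\sup_K|g-\mathrm{id}|$.

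**Step 1: a Lipschitz estimate.** We show that for every compact $L\subset Y$ there are a compact $K\subset X$ and $C>0$ such that
$$|\Phi(g)|_L\le C|g|_K\tag{2}$$
whenever $|g|_K$ is small. We use H. Cartan's averaging trick.

Let $L_1$ be a compact neighbourhood of $L$. By Cauchy's estimates there is $\varepsilon>0$ with the following property. If $S$ is a holomorphic map from $Y$ to the ambient space and $|S|_{L_1}\le\varepsilon$, then
$$|S(p)-S(q)|\ge\tfrac12|p-q|\qquad(p\in L,\ q\in Y,\ |p-q|\le\varepsilon).$$
Choose a compact $K_0$ and $\delta>0$ so that $|g|_{K_0}\le\delta$ implies $|\Phi(g)|_{L_1}\le\varepsilon$. Let $K$ be the closed $\delta$-neighbourhood of $K_0$ in $X$.

Suppose $0<|g|_K\le\delta$, and put $r=\lfloor\delta/|g|_K\rfloor$. Then $|g^j|_{K_0}\le\delta$ for $0\le j\le r$. Set $h=\Phi(g)$ and $S=r^{-1}\sum_{j=0}^{r-1}h^j$. Since $S\circ h-S=(h^r-\mathrm{id})/r$, we obtain $|h|_L\le2\varepsilon/r$. This proves (2). The same argument applies to $\Phi^{-1}$.

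**Step 2: the differential of $\Phi$.** Fix a nonprincipal ultrafilter on $\mathbb N$. Say that a sequence $(g_j)$ in $G_X$ has *velocity* $V$ if $j(g_j-\mathrm{id})$ is locally uniformly bounded and converges to $V$ along the ultrafilter. By Montel's theorem, boundedness alone guarantees a velocity $V\in\mathfrak g_X$. Velocities add under composition, change sign under inversion, and are pushed forward under conjugation.

Velocities are dense in $\mathfrak g_X$. Indeed, by (D1), the finite sums of complete fields that belong to $\mathfrak g_X$ are dense there. For such a sum, compose the time-$1/j$ flows of the summands. If $E=\{x\}$, this composition moves $x$ by $O(j^{-2})$. We correct this using flows, for times $O(j^{-2})$, of complete fields spanning $T_xX$.

If $(g_j)$ has velocity $V$, then by (2) the sequence $(\Phi(g_j))$ has a velocity $V'$ with $\sup_L|V'|\le C\sup_K|V|$. Thus $V\mapsto V'$ is well defined, additive and continuous. Using also $\Phi^{-1}$, we see that it extends to a real linear homeomorphism $\Phi':\mathfrak g_X\to\mathfrak g_Y$ with
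$$\Phi'(g_*W)=\Phi(g)_*\Phi'(W).$$
If $(g_j)$ has velocity $V$, then $j((g_j)_*W-W)$ tends to $[W,V]$ along the ultrafilter. It follows that $\Phi'$ preserves brackets.

**Step 3: recovering points.** For $q\in Y\setminus E'$, put
$$\mathfrak h_q=\{V\in\mathfrak g_X:\Phi'(V)(q)=0\}.$$
This is a closed real subalgebra of finite codimension in $\operatorname{Vect}(X)$. Let $\Sigma(q)$ be the set of common zeros of $I(\mathfrak h_q)$ outside $E$. It is finite by Lemma 10, and $\Sigma(\Phi(g)q)=g\Sigma(q)$.

Suppose that $\Sigma(q)$ is empty. By Cartan's theorem, a closed ideal of $\mathcal O(X)$ consists of all sections of the ideal sheaf it generates. By the Nullstellensatz, $I(\mathfrak h_q)$ therefore contains the ideal $J$ of functions vanishing to some fixed order on $E$. Here $J=\mathcal O(X)$ if $E$ is empty. Since $J$ is $G_X$-invariant and $G_Y$ is transitive on $Y\setminus E'$, the map $\Phi'$ annihilates $J\operatorname{Vect}(X)$. This contradicts its injectivity.

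By transitivity, all the sets $\Sigma(q)$ have the same cardinality $k\ge1$. By $k$-transitivity of $G_X$, every $k$-element subset of $X\setminus E$ occurs. By $2$-transitivity of $G_Y$, the number $|\Sigma(q)\cap\Sigma(q')|$ is the same for all $q\ne q'$. It must be zero, because disjoint sets occur. Hence $k=1$ and $\Sigma$ is a bijection. Its inverse $\psi:X\setminus E\to Y\setminus E'$ satisfies $\psi g=\Phi(g)\psi$.

**Step 4: regularity.** Fix $p_0\in X\setminus E$. By (D1), there are complete fields whose values on $E\cup\{p_0\}$ form a basis of the direct sum of the tangent spaces at these points. Composing their flows and using the inverse function theorem, we obtain a holomorphic family $g_p\in G_X$, for $p$ near $p_0$, with $g_p(p_0)=p$. Then
$$\psi(p)=\Phi(g_p)\psi(p_0),\qquad \psi(p')=\Phi(g_{p'}g_p^{-1})\psi(p).$$
The first identity shows that $\psi$ is continuous. The second, together with (2), shows that it is locally Lipschitz. The same holds for $\psi^{-1}$.

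By Lemma 9, $\psi$ is biholomorphic or antibiholomorphic. In the pointed case, Hartogs' theorem extends $\psi$ and its inverse across $x$ and $y$. The extensions are mutually inverse, so $\psi(x)=y$. ∎

### Proof of Theorem D

Write $\rho(g)=\psi g\psi^{-1}\in\operatorname{Aut}(M)$. We first show that $\psi^{-1}(U)$ is relatively compact for some nonempty open set $U\subset M$.

Suppose not, and let $(U_j)$ be a countable base of nonempty open sets. Start with $g_0\ne\mathrm{id}$. Suppose that $g_j\in\operatorname{Aut}(X)$ fixes points $x_i\in\psi^{-1}(U_i)$ for $1\le i\le j$. For any compact $K$ containing these points, we can choose $x_{j+1}\in\psi^{-1}(U_{j+1})$ outside $\widehat K\cup g_j^{-1}(\widehat K)$. By (D2), some automorphism $h$, arbitrarily close to the identity on $K$, fixes $x_1,\dots,x_j$ and sends $g_j(x_{j+1})$ to $x_{j+1}$. Put $g_{j+1}=hg_j$.

We can make $g_{j+1}$ arbitrarily close to $g_j$ in a complete metric on $\operatorname{Aut}(X)$. So we can arrange that $g_j\to g\ne\mathrm{id}$. But $\rho(g)$ fixes the dense set $\{\psi(x_j)\}$, a contradiction.

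Now let $\psi^{-1}(U)\subset K$ with $K$ compact. Take $x\in\psi^{-1}(U)$ and an open neighbourhood $O$ of $x$. Every point of $K\setminus O$ can be moved out of $K$ by an automorphism fixing $x$. By compactness, finitely many such automorphisms $h_i$ satisfy
$$K\cap\bigcap_i h_i^{-1}(K)\subset O.$$
Then $U\cap\bigcap_i\rho(h_i)^{-1}(U)$ is a neighbourhood of $\psi(x)$ that $\psi^{-1}$ maps into $O$. By transitivity, $\psi^{-1}$ is continuous everywhere.

By Baire's theorem, $\psi^{-1}(L)$ has nonempty interior for some compact $L\subset M$. The map $\psi$ is continuous there, hence everywhere by transitivity. So $\psi$ is a homeomorphism.

Finally, choose complete fields forming a real basis of $T_xX$, with flows $\varphi^1_t,\dots,\varphi^r_t$. By (S2), the flows $\rho(\varphi^i_t)$ are smooth. The identity
$$\psi(\varphi^1_{t_1}\cdots\varphi^r_{t_r}x)=\rho(\varphi^1_{t_1})\cdots\rho(\varphi^r_{t_r})\psi(x)$$
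shows that $\psi$ is smooth near $x$, hence everywhere. Lemma 9 completes the proof. ∎
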